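\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}

\begin{document}
\title[Elastic bodies with free boundary]{Strichartz estimates for elastic bodies with free boundary: well-posedness below $H^{7/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that three-dimensional nonlinear elastodynamics in a bounded body with traction-free boundary is locally well-posed in $H^s\times H^{s-1}$ for a range of $s$ below the energy threshold $7/2$. The material may be arbitrarily anisotropic, and the data may be large. The proof rests on a Strichartz estimate up to the boundary for rough coefficients, which requires no information on multiplicities or curvature of the characteristic surface. The possible obstruction is a packet of surface waves that travels without dispersion. We exclude such packets by means of the Stroh formalism.
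\end{abstract}
\maketitle

\section{Introduction and main results}

The motion of a hyperelastic body is described by its \emph{deformation} $u:[0,T]\times\Omega\to\R^3$, where the reference configuration $\Omega\subseteq\R^3$ is a smooth bounded domain with outer normal $\nu$. In the absence of external forces, $u$ solves
\begin{equation}\label{eq:Elasticity}
\left\{\begin{array}{rll}
\partial_t^2u\!\!\!&=\dv DW(\nabla u)&\text{in }(0,T)\times\Omega,\\
DW(\nabla u)\nu\!\!\!&=0&\text{on }(0,T)\times\partial\Omega,\\
(u,\partial_tu)(0)\!\!\!&=(u_0,u_1)\in H^s\times H^{s-1}.
\end{array}\right.
\end{equation}
This is a free boundary problem in Lagrangian coordinates. The \emph{stored energy} $W$ is defined on an open set $\mathcal O$ of invertible $3\times3$ matrices. It is frame indifferent, that is, $W(F)=\widetilde W(\frac12F^tF)$ for a smooth function $\widetilde W$ of a symmetric matrix. For $3<s<\frac72$ the data have to satisfy the compatibility conditions
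\begin{equation}\label{eq:Compatibility}
DW(\nabla u_0)\nu=0,\qquad (D^2W(\nabla u_0)\nabla u_1)\nu=0\qquad\text{on }\partial\Omega.
\end{equation}

Energy estimates for \eqref{eq:Elasticity} require control of $\partial_t\nabla u$ in $L^1_tL^\infty_x$, which Sobolev embedding provides for $s>\frac72$. In this range Hughes--Kato--Marsden \cite{HKM} proved local well-posedness on $\R^3$. Clamped bodies were treated by Dafermos--Hrusa \cite{DH}. The traction problem was solved by Shibata--Nakamura \cite{SN}, Shibata--Kikuchi \cite{SK}, and Koch \cite{Koch}. The best of these results need $s\geq4$.

For scalar wave equations on $\R^d$, Strichartz estimates lead below the energy threshold, see \cite{BC,Tataru,ST}. In elasticity on the full space, improvements are known for incompressible neo-Hookean materials \cite{AK,Zhang}. For admissible harmonic materials, An--Chen--Yu \cite{ACYu} reached $H^{3+}$ for the divergence part, with the curl part in $H^{4+}$. An--Chen--Yin \cite{ACYin} showed ill-posedness in $H^3$. Closest to the present work in the treatment of anisotropy is the paper of Schippa--Schnaubelt \cite{SS} on Maxwell equations in $\R^3$. For Maxwell equations on domains we refer to \cite{BS}, and for free boundaries of fluids at low regularity to \cite{ABZ,LZ}. We are not aware of a previous well-posedness result for \eqref{eq:Elasticity} with $s\leq\frac72$.

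There are three difficulties. The characteristics have variable multiplicity. The boundary condition couples the modes and cannot be removed by reflection. Finally, the free boundary carries Rayleigh waves, whose dispersion is not governed by the characteristic surface.

We impose the following conditions on the initial deformation.

\begin{assumption}\label{Assumption}
We have $\nabla u_0(\overline\Omega)\subseteq\mathcal O$, and
\begin{itemize}
\item[(a)] there are $c,m>0$ such that
\[
\int_\Omega D^2W(\nabla u_0)\nabla v:\nabla v\,dx+m\|v\|_{L^2}^2\geq c\|v\|_{H^1}^2\quad\text{for all }v\in H^1(\Omega;\R^3);
\]
\item[(b)] the Hessian $D^2\widetilde W(\frac12\nabla u_0^t\nabla u_0)$ is positive definite at each point of $\partial\Omega$.
\end{itemize}
\end{assumption}

Part (a) is the hyperbolicity condition of the classical theory. If the material has a stress-free state $F=1$ with positive definite elastic moduli, then Korn's inequality yields (a) and (b) whenever $\|\nabla u_0-1\|_{L^\infty}$ is small. This covers every crystal class and does not restrict the size of the data in $H^s\times H^{s-1}$. For Saint Venant--Kirchhoff materials, (b) holds at all strains.

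Let $\mathcal D^s\subseteq H^s\times H^{s-1}$ be the set of data which satisfy \eqref{eq:Compatibility} and Assumption~\ref{Assumption}. In the next two theorems, $\gamma\in(0,\frac18]$ is the same absolute constant.

\begin{theorem}\label{thm:LWP}
Let $\frac72-\gamma<s<\frac72$. For every element of $\mathcal D^s$ there are a neighbourhood $\mathcal U$ in $\mathcal D^s$ and a time $T>0$ such that, for all $(u_0,u_1)\in\mathcal U$, problem \eqref{eq:Elasticity} has a unique solution
\begin{equation}\label{eq:Class}
u\in\bigcap_{j=0}^3C^j([0,T];H^{s-j}(\Omega)).
\end{equation}
It satisfies $\partial_t\nabla u\in L^2(0,T;L^\infty(\Omega))$, and the data-to-solution map is continuous from $\mathcal U$ to the space in \eqref{eq:Class}.
\end{theorem}

The number $\gamma$ is independent of $W$, $\Omega$, and the data. It comes from quantifier elimination. We do not compute it, and we do not determine the optimal Sobolev exponent.

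To state the linear estimate, we fix some notation. A \emph{tensor} is a family $A=(A^{jk})_{j,k=1}^3$ of real $3\times3$ matrices with $(A^{jk})^t=A^{kj}$. It acts on a matrix $H$ with columns $H_k$ by $(AH)_j=\sum_kA^{jk}H_k$. We call $A$ \emph{elliptic} if $A(\xi)=\sum\xi_j\xi_kA^{jk}$ is positive definite for $\xi\neq0$. On a domain $U$ we define $\Div\Sigma\in H^1(U)'$ by
\[
\langle\Div\Sigma,\varphi\rangle=-\int_U\Sigma:\nabla\varphi\,dx,\qquad\varphi\in H^1(U).
\]
The first two lines of \eqref{eq:Elasticity} then read $\partial_t^2u=\Div DW(\nabla u)$. We abbreviate $L^pL^q=L^p_tL^q_x$.

On $\R^3_+=\{(x',x_3):x_3>0\}$ we write $\eta=(\tau,\xi')$ for the frequency dual to $(t,x')$. For $v,\tilde v\in H^1(\R_+;\C^3)$ we set $\nabla_{\xi'}v=(i\xi_1v,i\xi_2v,v')$ and
\[
a_\eta(v,\tilde v)=\int_0^\infty\big(A\nabla_{\xi'}v:\overline{\nabla_{\xi'}\tilde v}-\tau^2v\cdot\overline{\tilde v}\big)\,dx_3.
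\]

\begin{definition}
Let $A$ be elliptic. We call $\eta$ a \emph{surface frequency} if $a_\eta(v,\cdot)=0$ for some $v\neq0$ in $H^1(\R_+;\C^3)$. The tensor has a \emph{flat branch} if the set of surface frequencies contains the graph $\tau=\ell(\xi')$ of an affine function over a disc. It is \emph{dispersive} if it has a neighbourhood in which no tensor has a flat branch. For other half-spaces these notions are defined by rotating $x$.
\end{definition}

\begin{theorem}\label{thm:Strichartz}
Let $A_*$ be a continuous field of elliptic tensors on $\overline\Omega$ such that $A_*(x)$ is dispersive for the tangent half-space at each $x\in\partial\Omega$. Let $\frac12-\gamma<\sigma<\frac12$ and $I=(-1,2)$. Then there are $q\in(3,6)$ and $\delta>0$ with the following property. If $A\in W^{1,16}(I\times\Omega)$ is a tensor field with $\|A-A_*\|_{L^\infty}\leq\delta$ and
\begin{equation}\label{eq:Linear}
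\partial_t^2w=\Div(A\nabla w+G)+F\quad\text{on }I\times\Omega,
\end{equation}
then
\begin{equation}\label{eq:Strichartz}
\|\nabla_{t,x}w\|_{L^2(0,1;L^q(\Omega))}\lesssim\|w\|_{H^{1+\sigma}(I\times\Omega)}+\|G\|_{H^1(I\times\Omega)}+\|F\|_{L^2(I\times\Omega)}.
\end{equation}
The constant is uniform for $A$ in bounded subsets of $W^{1,16}$.
\end{theorem}

Sobolev embedding reaches an exponent $q>3$ only for $\sigma>\frac12$. Some condition on surface waves is needed for a gain, because a flat branch produces packets that travel rigidly at every scale. In two dimensions all Rayleigh waves travel in this way. In three dimensions we prove that this does not happen.

\begin{theorem}\label{thm:NoFlat}
Let $s>3$ and $(u_0,u_1)\in\mathcal D^s$. Then $D^2W(\nabla u_0(x))$ is dispersive for the tangent half-space at each $x\in\partial\Omega$. In particular, no positive definite stiffness tensor of classical linear elasticity has a flat branch.
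\end{theorem}

Subsonic surface waves are described by the theory of Stroh \cite{Stroh} and Barnett--Lothe \cite{BL}, see also \cite{Hansen}. Theorem~\ref{thm:NoFlat} also covers supersonic surface waves, which exist for special materials (cf.\ \cite{Ting}).

We prove Theorem~\ref{thm:Strichartz} by freezing the coefficients on small cubes, as in the short-time arguments of Bahouri--Chemin \cite{BC} and Tataru \cite{Tataru}. Like \cite{Tataru}, we measure solution and error in $L^2_{t,x}$. For the frozen problem we first estimate the trace of the solution. It is small unless its frequency lies in a thin semialgebraic set without flat pieces, where the stationary set method of Basu--Guo--Zhang--Zorin-Kranich \cite{BGZZ} gives dispersion. We then regard the trace as a source for the equation on the full space. There we pass from the matrix symbol to its determinant by the adjugate, as was done for Maxwell equations in \cite{SS}.

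\smallskip
\emph{Outline of the paper.} Section~\ref{sec:Constant} treats constant coefficients on the half-space, and Section~\ref{sec:Rough} contains the proof of Theorem~\ref{thm:Strichartz}. In Section~\ref{sec:Nonlinear} we deduce Theorem~\ref{thm:LWP} from Theorems~\ref{thm:Strichartz} and~\ref{thm:NoFlat}. The latter is proved in Section~\ref{sec:Surface}, which is independent of the other sections.

\section{Estimates on the half-space for constant coefficients}\label{sec:Constant}

We use three facts on semialgebraic sets. Here complexity refers to the number and the degrees of the defining polynomials.
\begin{itemize}
\item[(S1)] A set defined by a first-order formula in polynomial inequalities is semialgebraic. Its complexity is bounded in terms of the number of variables and the number and degrees of the polynomials \cite[Theorem~14.16]{BPR}.
\item[(S2)] Within a fixed disc, the $\rho$-neighbourhood of a plane algebraic curve of bounded degree has area $O(\rho)$, see \cite{Wongkew}.
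\item[(S3)] A bounded semialgebraic function $\phi$ of bounded complexity on a fixed cube $Q$ satisfies $|\int_Qe^{i\phi}|\lesssim\sup_\mu|\{\mu\leq\phi\leq\mu+1\}|$, see \cite[Theorem~1.1]{BGZZ}.
\end{itemize}
In (S3) we can replace $Q$ by a semialgebraic subset of bounded complexity. To see this, redefine $\phi$ on the complement as $n$ times the first coordinate and let $n\to\infty$.

\subsection{Functions with thin semialgebraic spectrum}

For $S\subseteq\R\times\R^d$, an affine function $\ell$ on $\R^d$, and $0<\kappa\leq\frac12$, we put
\[
S_{\ell,\kappa}=\{\xi\in\R^d:(\tau,\xi)\in S\text{ for some $\tau$ with }|\tau-\ell(\xi)|\leq\kappa\}.
\]

\begin{lemma}\label{lem:Thin}
Let $S$ be a semialgebraic subset of a fixed ball, of bounded complexity. Suppose that $|S_{\ell,\kappa}|\leq r$ for every affine $\ell$. If $\hat f$ vanishes outside $S$, then
\[
\|f\|_{L^2L^\infty}\lesssim(r|\log\kappa|)^{1/2}\|f\|_{L^2}.
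\]
\end{lemma}

\begin{proof}
Let $S'=S+[-\kappa,\kappa]\times\{0\}$. Every affine graph meets $S'$ over a set of measure at most $r$. By Fubini's theorem, $|S'|\lesssim r$, and each slab $\{\mu\leq t\tau+x\cdot\xi\leq\mu+1\}$ meets $S'$ in measure at most $r/|t|$. Hence (S3) gives $|\widehat{1_{S'}}(t,x)|\lesssim r(1+|t|)^{-1}$.

Let $b$ be the convolution in $\tau$ of $1_{S'}$ with a standard mollifier supported in $[-\kappa,\kappa]$. Then $b\geq0$, $b=1$ on $S$, and
\[
|\hat b(t,x)|\lesssim r(1+|t|)^{-1}(1+\kappa|t|)^{-1}.
\]
By Young's inequality, $b(D):L^2L^1\to L^2L^\infty$ has norm $O(r|\log\kappa|)$. The claim follows by duality from $|(f,g)|\leq\|f\|_{L^2}(b(D)g,g)^{1/2}$.
\end{proof}

\subsection{The trace on the boundary}

In the rest of this section, $\mathcal K$ is a closed ball of elliptic tensors, $A\in\mathcal K$, $|\eta|\leq4$, and $0<\kappa\leq\frac12$. Implicit constants may depend on $\mathcal K$, but exponents are absolute.

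Since $A^{33}>0$, we have
\begin{equation}\label{eq:Garding1D}
a_\eta(v,v)\geq c\|v\|_{H^1}^2-C\|v\|_{L^2}^2.
\end{equation}
Thus $a_{(0,\xi')}$ defines a self-adjoint operator $H(\xi')$ on $L^2(\R_+;\C^3)$ with form domain $H^1$. The surface frequencies are the points $\eta$ for which $\tau^2$ is an eigenvalue of $H(\xi')$. For $j=1,2,3$, let $\varphi_j\in H^1$ be the solution of
\begin{equation}\label{eq:Green}
a_\eta(\varphi_j,v)-i\kappa(\varphi_j,v)=\overline{v(0)}\cdot e_j\qquad\text{for all }v\in H^1,
\end{equation}
and set $\Theta(\kappa,A,\eta)=\kappa^2\sum_j\|\varphi_j\|_{L^2}^2$.

\begin{lemma}\label{lem:Theta}
There is an absolute constant $n\in\N$ with the following property. If no tensor in $\mathcal K$ has a flat branch, then for $\rho=C_{\mathcal K}\kappa^{1/n}$ the set
\[
S=\{\eta:|\eta|\leq4,\ \Theta(\kappa,A,\eta)\geq\rho\}
\]
is semialgebraic of bounded complexity, and $|S_{\ell,\kappa}|\lesssim\rho$ for all affine $\ell$.
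\end{lemma}

\begin{proof}
The function $\Theta$ is continuous. By the spectral theorem,
\[
\Theta=\int\frac{\kappa^2}{(\mu-\tau^2)^2+\kappa^2}\,d\omega(\mu),\qquad\int\frac{d\omega(\mu)}{1+|\mu|}<\infty,
\]
where $\omega$ is the sum of the spectral measures of the three functionals in \eqref{eq:Green} with respect to $H(\xi')$. Hence $\Theta$ is nondecreasing in $\kappa$, and it tends to $0$ as $\kappa\to0$ unless $\eta$ is a surface frequency.

Moreover, $\Theta$ is semialgebraic. Indeed, the choice $v=\varphi_j$ in \eqref{eq:Green} gives $\Theta=\kappa\sum_j\operatorname{Im}\varphi_j(0)\cdot e_j$. The function $\varphi_j$ is the unique decaying solution of a second order ordinary differential equation with $(A\nabla_{\xi'}\varphi_j)(0)e_3=-e_j$. We write this equation as $Y'=iMY$ for $Y=(\varphi_j,\varphi_j')$, where $M$ is rational in $(\kappa,A,\eta)$. A solution decays if and only if $\prod_{l=1}^6(M-p_l)Y(0)=0$ for some $p_l$ with $\operatorname{Im}p_l>0$. Now (S1) applies.

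Let $r(\kappa)$ be the supremum of all $r\in(0,1]$ for which there are $A\in\mathcal K$, an affine $\ell$, and a disc of radius $r$ contained in
\[
\{\eta:|\eta|\leq4,\ \Theta(\kappa,A,\eta)\geq r\}_{\ell,\kappa}.
\]
We set $r(\kappa)=0$ if there is no such $r$. We claim that $r(\kappa)\to0$ as $\kappa\to0$. Otherwise we find $\kappa_k\to0$ and corresponding $A_k$, $\ell_k$, and discs with one fixed $r>0$. Since $|\ell_k|\leq5$ on these discs, we may assume that $A_k\to A$, $\ell_k\to\ell$, and that the discs converge. Let $\xi'$ lie in the interior of the limiting disc. There are $\tau_k\to\ell(\xi')$ such that, for fixed $\kappa$ and large $k$,
\[
\Theta(\kappa,A_k,(\tau_k,\xi'))\geq\Theta(\kappa_k,A_k,(\tau_k,\xi'))\geq r.
\]
Letting first $k\to\infty$ and then $\kappa\to0$, we see that $(\ell(\xi'),\xi')$ is a surface frequency of $A$. So $A$ has a flat branch, which is a contradiction.

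By (S1), the graph of $r(\cdot)$ is semialgebraic and lies on an algebraic curve whose degree is at most an absolute constant $n$. Either $r$ vanishes near $0$, or the leading exponent of its Puiseux expansion is a positive rational number with denominator at most $n$. Thus $r(\kappa)<\rho=C_{\mathcal K}\kappa^{1/n}$.

We may assume $\rho\leq1$. Then $S_{\ell,\kappa}$ contains no disc of radius $\rho$, so it lies in the $\rho$-neighbourhood of its boundary. We conclude by (S1) and (S2).
\end{proof}

We now consider $w\in H^1(\R\times\R^3_+)$ and $\Sigma,F\in L^2(\R\times\R_+^3)$ such that
\begin{equation}\label{eq:Frozen}
\partial_t^2w=\Div\Sigma+F,\qquad\hat w=\hat\Sigma=\hat F=0\ \text{ for }|\eta|>4.
\end{equation}
Here the Fourier transform is taken in $(t,x')$. We write
\[
G=\Sigma-A\nabla w,\qquad\mathcal N=\|w\|_{H^1}+\kappa^{-1}\big(\|G\|_{L^2}+\|F\|_{L^2}\big),
\]
and denote the trace of $w$ on $x_3=0$ by $w_b$.

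\begin{lemma}\label{lem:Trace}
If no tensor in $\mathcal K$ has a flat branch, then $\|w_b\|_{L^2_tL^\infty_{x'}}\lesssim\kappa^{\frac1{4n}}\mathcal N$.
\end{lemma}

\begin{proof}
For almost every $\eta$ we have $a_\eta(\hat w,v)=(\hat F,v)-(\hat G,\nabla_{\xi'}v)$ for all $v\in H^1$. We take $v=\varphi_j$ here and $v=\hat w$ in \eqref{eq:Green}. Since \eqref{eq:Garding1D} and \eqref{eq:Green} imply $\|\varphi_j\|_{H^1}\lesssim1+\|\varphi_j\|_{L^2}$, we obtain
\[
|\hat w_b(\eta)|\lesssim(\Theta^{1/2}+\kappa)\big(\|\hat w(\eta)\|_{L^2}+\kappa^{-1}\|\hat G(\eta)\|_{L^2}+\kappa^{-1}\|\hat F(\eta)\|_{L^2}\big).
\]
Let $S$ and $\rho$ be as in Lemma~\ref{lem:Theta}. By Plancherel's theorem and Bernstein's inequality, the frequencies outside $S$ contribute $O((\rho^{1/2}+\kappa)\mathcal N)$. By Lemma~\ref{lem:Thin} and $\|w_b\|_{L^2}\lesssim\mathcal N$, the frequencies in $S$ contribute $O((\rho|\log\kappa|)^{1/2}\mathcal N)$.
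\end{proof}

\subsection{From the boundary to the interior}

\begin{proposition}\label{prop:Frozen}
There is an absolute constant $\gamma_1>0$ such that the following holds. Assume \eqref{eq:Frozen}, and suppose that no tensor in $\mathcal K$ has a flat branch or that $w_b=0$. Then
\[
\|w\|_{L^2L^\infty}+\|\Sigma e_3\|_{L^2L^\infty}\lesssim\kappa^{\gamma_1}\mathcal N.
\]
\end{proposition}

\begin{proof}
Let $0<h\leq\frac12$ and $k\in C_c^\infty(0,1)$ with $\int k=1$. We average in the normal direction by
\[
M_hf(t,x)=\int k(y)f(t,x',x_3+hy)\,dy.
\]
Equation \eqref{eq:Frozen} expresses $\partial_3\Sigma e_3$ by $F$ and tangential derivatives of $w$ and $\Sigma$. For $f\in\{w,\Sigma e_3\}$, Bernstein's inequality in $x'$ therefore yields
\[
\|f-M_hf\|_{L^2L^\infty}\lesssim h^{1/2}\|\partial_3f\|_{L^2}\lesssim h^{1/2}\mathcal N.
\]
It also gives $\|M_hG\|_{L^2L^\infty}\lesssim h^{-1/2}\kappa\mathcal N$.

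Let $V=1_+w$ be the extension of $w$ by zero. On $x_3>0$ we have $M_hw=M_hV$ and $M_h\nabla w=\nabla M_hV$. So it remains to estimate $b(D)V$, where $b$ is the symbol of $\partial_x^\alpha M_h$, $|\alpha|\leq1$, times a function in $C_c^\infty(\R^3_\eta)$ which equals $1$ for $|\eta|\leq4$. With $P(\tau,\xi)=A(\xi)-\tau^2$, we have
\begin{equation}\label{eq:Extension}
P(D)V=1_+F+\dv(1_+G)-\sum_j\partial_j\big(A^{j3}w_b\otimes\delta_{x_3=0}\big)\quad\text{on }\R^4.
\end{equation}
Let $p=\det P$ and $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. We split
\[
b=b_0+b_1P,\qquad b_0=b\,\chi(p/h),\qquad b_1=b\,\frac{1-\chi(p/h)}{p}\operatorname{adj}P.
\]

The spectrum of $b_0(D)V$ lies in $S=\{|\eta|\leq4,\ |p|\leq2h\}$. By ellipticity this set is uniformly bounded. For $\xi\in S_{\ell,h}$ we thus have $|p(\ell(\xi),\xi)|\lesssim h$. Choose a unit vector $e\perp\nabla\ell$. On each line parallel to $e$, the function $p(\ell(\xi),\xi)$ is a polynomial of degree six with leading coefficient $\det A(e)\gtrsim1$. Hence $|S_{\ell,h}|\lesssim h^{1/6}$, and Lemma~\ref{lem:Thin} gives
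\[
\|b_0(D)V\|_{L^2L^\infty}\lesssim h^{1/13}\mathcal N.
\]

The symbol $b_1$ is a Schwartz function, and each of its seminorms grows at most polynomially in $1/h$. The kernel of $b_1(D)$ and its gradient are therefore $O(h^{-C_0}(1+|t|+|x|)^{-5})$ with an absolute constant $C_0\geq1$. From \eqref{eq:Extension} and Lemma~\ref{lem:Trace} we infer
\[
\|b_1(D)P(D)V\|_{L^2L^\infty}\lesssim h^{-C_0}\big(\|F\|_{L^2}+\|G\|_{L^2}+\|w_b\|_{L^2_tL^\infty_{x'}}\big)\lesssim h^{-C_0}\kappa^{\frac1{4n}}\mathcal N.
\]
The choice $h=\frac12\kappa^{1/(8nC_0)}$ proves the claim.
\end{proof}

\section{Proof of the Strichartz estimate for rough coefficients}\label{sec:Rough}

In this section we prove Theorem~\ref{thm:Strichartz} with $\gamma=\min(\frac{\gamma_1}{12},\frac18)$. We normalize the right-hand side of \eqref{eq:Strichartz} to be $1$. Note that $W^{1,16}(I\times\Omega)\subseteq C^{3/4}$.

\subsection{Reduction to the half-space}

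If $\partial_t^2w=\Div\Sigma+F$ and $\chi$ is smooth, then
\begin{equation}\label{eq:Cutoff}
\partial_t^2(\chi w)=\Div(\chi\Sigma)+\chi F-\Sigma\nabla\chi+2\partial_t\chi\,\partial_tw+(\partial_t^2\chi)w.
\end{equation}
For $\Sigma=A\nabla w+G$ we have $\chi\Sigma-A\nabla(\chi w)=\chi G-A(w\otimes\nabla\chi)$, which is bounded in $H^1$. By a partition of unity, we may thus assume that $w$, $F$, and $G$ are compactly supported in time and supported near a point $x_0\in\overline\Omega$.

Let $x_0\in\partial\Omega$. After a rigid motion, $x_0=0$ and $\Omega$ is locally given by $x_3>\zeta(x')$ with $\nabla\zeta(0)=0$. The map $x\mapsto(x',x_3-\zeta(x'))$ preserves volume, and hence the form of \eqref{eq:Linear}. If the neighbourhood and $\delta$ are small, the transformed coefficients lie in a closed ball $\mathcal K$ of elliptic tensors without flat branches. Taking convex combinations with the centre of $\mathcal K$, we extend them to a field $A\in C^{3/4}(\R\times\overline{\R^3_+};\mathcal K)$.

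If $x_0\in\Omega$, we translate the neighbourhood into $\R^3_+$ and extend in the same way. Then $\mathcal K$ consists of elliptic tensors and $w_b=0$. The operations below preserve the vanishing of the trace. In both cases Proposition~\ref{prop:Frozen} is available. A finite covering of $\overline\Omega$ determines $\delta$.

\subsection{Freezing the coefficients}

Let $1=\sum_{\lambda\in2^{\N_0}}S_\lambda$ be a Littlewood--Paley decomposition in $(t,x')$, where the symbol of $S_\lambda$ is supported in $|\eta|\leq2\lambda$. Let $\Sigma=A\nabla w+G$. By Young's inequality, the commutator $[S_\lambda,A]$ has norm $O(\lambda^{-3/4})$ on $L^2$. Hence
\[
\lambda\|S_\lambda w\|_{L^2}+\|\nabla_{t,x}S_\lambda w\|_{L^2}\lesssim\lambda^{-\sigma},\qquad\|S_\lambda\Sigma-A\nabla S_\lambda w\|_{L^2}\lesssim\lambda^{-3/4}.
\]
We write $z=(t,x)$ and rescale by
\[
(\tilde w,\tilde\Sigma,\tilde F,\tilde A)(z)=(\lambda S_\lambda w,\,S_\lambda\Sigma,\,\lambda^{-1}S_\lambda F,\,A)(z/\lambda).
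\]
Then $\partial_t^2\tilde w=\Div\tilde\Sigma+\tilde F$. Set $\kappa=\frac12\lambda^{-1/4}$. Since $\sigma<\frac12$, we obtain
\begin{equation}\label{eq:Rescaled}
\|\tilde w\|_{H^1}+\|\tilde\Sigma\|_{L^2}+\kappa^{-1}\big(\|\tilde\Sigma-\tilde A\nabla\tilde w\|_{L^2}+\|\tilde F\|_{L^2}\big)\lesssim\lambda^{2-\sigma}.
\end{equation}

Choose $\chi\in\mathcal S(\R^4)$ with Fourier support in the unit ball and $\chi\geq1$ on $[0,1]^4$. For $j\in\Z^3\times\N_0$, let $\chi_j(z)=\chi(\kappa z-j)$ and $A_j=\tilde A(j/\kappa)$. The functions $\chi_j\tilde w$ and $\chi_j\tilde\Sigma$ satisfy \eqref{eq:Frozen}, with the source given by \eqref{eq:Cutoff}. Moreover,
\[
\chi_j\tilde\Sigma-A_j\nabla(\chi_j\tilde w)=\chi_j(\tilde\Sigma-\tilde A\nabla\tilde w)+\chi_j(\tilde A-A_j)\nabla\tilde w-A_j(\tilde w\otimes\nabla\chi_j).
\]
Each derivative of $\chi_j$ gains a factor $\kappa$, and
\[
|\tilde A(z)-A_j|\lesssim(\kappa\lambda)^{-3/4}|\kappa z-j|^{3/4}\lesssim\kappa|\kappa z-j|^{3/4}.
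\]
Let $\mathcal N_j$ be the quantity $\mathcal N$ for $\chi_j\tilde w$, $\chi_j\tilde\Sigma$, and $A_j$. The rapid decay of $\chi$ and \eqref{eq:Rescaled} imply $\sum_j\mathcal N_j^2\lesssim\lambda^{2(2-\sigma)}$.

We apply Proposition~\ref{prop:Frozen} for each $j$ and use $\|f(t)\|_{L^\infty}^2\leq\sum_j\|\chi_jf(t)\|_{L^\infty}^2$. After scaling back, this yields
\[
\lambda\|S_\lambda w\|_{L^2L^\infty}+\|S_\lambda\Sigma e_3\|_{L^2L^\infty}\lesssim\lambda^{\frac32-\sigma-\frac{\gamma_1}4}.
\]
The corresponding norms in $L^2L^2$ are $O(\lambda^{-\sigma})$. H\"older's inequality gives
\[
\lambda\|S_\lambda w\|_{L^2L^q}+\|S_\lambda\Sigma e_3\|_{L^2L^q}\lesssim\lambda^{-\sigma+(1-\frac2q)(\frac32-\frac{\gamma_1}4)}.
\]
For $q=3$ the exponent equals $\frac12-\frac{\gamma_1}{12}-\sigma<0$. It remains negative for some $q\in(3,6)$. Summing over $\lambda$, we bound $\nabla_{t,x'}w$ and $\Sigma e_3$ in $L^2L^q$. Finally,
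\[
\partial_3w=(A^{33})^{-1}\big(\Sigma e_3-A^{31}\partial_1w-A^{32}\partial_2w-Ge_3\big),
\]
and $G$ is bounded in $L^2H^1\subseteq L^2L^q$. This proves Theorem~\ref{thm:Strichartz}. \qed

\section{Application to nonlinear elastodynamics}\label{sec:Nonlinear}

We now prove Theorem~\ref{thm:LWP}. As in the classical theory \cite{DH,SK,Koch}, we couple a hyperbolic equation for a time derivative of $u$ with an elliptic equation for $u$.

Write $s=3+\sigma$ and $H^{-r}=H^r(\Omega)'$ for $0<r\leq1$. Dots denote time derivatives. Since $\sigma<\frac12$, extension by zero is bounded on $H^\sigma$, and so is $\Div:H^\sigma\to H^{\sigma-1}$. Since $\sigma>\frac38$, we have $H^\sigma\subseteq L^{8/3}$ and $H^{1+\sigma}\subseteq L^{16}$. For $0\leq r\leq2$ and $3<q\leq6$ we use the product rules
\begin{equation}\label{eq:Products}
\begin{gathered}
H^2\cdot H^r\subseteq H^r,\qquad H^2\cdot W^{1,q}\subseteq W^{1,q},\qquad W^{1,q}\cdot H^\sigma\subseteq H^\sigma,\\
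H^{5/4}\cdot H^{5/4}\subseteq H^1,\qquad H^{5/4}\cdot H^1\subseteq H^\sigma.
\end{gathered}
\end{equation}

Fix $(u_0^*,u_1^*)\in\mathcal D^s$, and let $A_*=D^2W(\nabla u_0^*)\in H^{2+\sigma}$. All constants may depend on these data. Assumption~\ref{Assumption}(a) implies that $A_*$ is elliptic. By Theorem~\ref{thm:NoFlat}, we can apply Theorem~\ref{thm:Strichartz} to $A_*$, which fixes $q$ and $\delta$. With $m$ from Assumption~\ref{Assumption}, we set $L_A=m-\Div A\nabla$.

\subsection{Elliptic estimates}

\begin{lemma}\label{lem:Elliptic}
The map $(f,G)\mapsto L_{A_*}^{-1}(f+\Div G)$ is bounded from $H^{r-1}\times H^r$ to $H^{r+1}$ for $0\leq r\leq2+\sigma$, and from $L^q\times W^{1,q}$ to $W^{2,q}$. There is a ball $\mathcal A$ of tensor fields around $A_*$ in $H^2$ on which $L_A$ is uniformly coercive and these bounds hold uniformly, with $r\leq2$.
\end{lemma}

\begin{proof}
The case $r=0$ is the Lax--Milgram lemma. For $r\geq1$ and for $W^{2,q}$, we are dealing with the problem
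\[
mv-\dv(A_*\nabla v)=f+\dv G,\qquad(A_*\nabla v)\nu=-G\nu.
\]
By coercivity, the frozen problems are elliptic and satisfy the complementing condition of \cite{ADN}. The a priori estimates follow by the usual localization. The errors are absorbed by means of
\[
\|ab\|_{H^r}\lesssim\|a\|_{L^\infty}\|b\|_{H^r}+\|a\|_{H^{2+\sigma}}\|b\|_{H^{r-1/2}}
\]
and of the Leibniz rule in $W^{1,q}$. Solvability follows by the continuity method along the segment from $A_*$ to the identity tensor. We obtain $0<r<1$ by interpolation. The last statement follows from \eqref{eq:Products} and a Neumann series.
\end{proof}

We take $\mathcal A$ so small that $\|A-A_*\|_{L^\infty}\leq\delta$ on $\mathcal A$. Let $f_*=mu_0^*-\Div DW(\nabla u_0^*)$, which belongs to $H^{1+\sigma}$ by \eqref{eq:Compatibility}.

\begin{lemma}\label{lem:Psi}
There are $\rho,\varepsilon>0$ such that, for $\|f-f_*\|_{H^1}\leq\varepsilon$, the equation
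\begin{equation}\label{eq:NonlinearElliptic}
mu-\Div DW(\nabla u)=f
\end{equation}
has a unique solution $u=\Psi(f)$ with $\|u-u_0^*\|_{H^3}\leq\rho$. We have $D^2W(\nabla u)\in\mathcal A$ and
\begin{equation}\label{eq:PsiLipschitz}
\|\Psi(f)-\Psi(\tilde f)\|_{H^{r+1}}\lesssim\|f-\tilde f\|_{H^{r-1}},\qquad0\leq r\leq2.
\end{equation}
Moreover, $\Psi$ is bounded and Lipschitz from bounded subsets of $H^{1+\sigma}$ to $H^s$.
\end{lemma}

\begin{proof}
For $h=u-u_0^*$ the equation reads $h=L_{A_*}^{-1}(f-f_*+\Div\mathcal R(h))$, where
\[
\mathcal R(h)=DW(\nabla u_0^*+\nabla h)-DW(\nabla u_0^*)-A_*\nabla h
\]
vanishes quadratically. Since $H^2$ is an algebra, the right-hand side is a contraction on a small ball of $H^3$. On this ball, Moser's estimates give
\begin{align*}
\|\mathcal R(h)\|_{H^{s-1}}&\lesssim\rho\|h\|_{H^s},\\
\|\mathcal R(h)-\mathcal R(\tilde h)\|_{H^{s-1}}&\lesssim\rho\|h-\tilde h\|_{H^s}+(1+\|h\|_{H^s}+\|\tilde h\|_{H^s})\|h-\tilde h\|_{H^3}.
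\end{align*}
For small $\rho$ and $f\in H^{1+\sigma}$, the first line bounds the iterates, and hence $h$, in $H^s$. The difference of two solutions solves $L_A(u-\tilde u)=f-\tilde f$, where $A\in\mathcal A$ is the average of $D^2W$ over the segment from $\nabla u$ to $\nabla\tilde u$. This gives \eqref{eq:PsiLipschitz}. The second line then yields the Lipschitz bound in $H^s$.
\end{proof}

\subsection{Energy estimates}

Let $\mathcal H^r=H^r\times H^{r-1}$ and
\[
\|w\|_X=\sum_{j=0}^2\|\partial_t^jw\|_{L^\infty H^{1+\sigma-j}}.
\]
We consider $A(t)\in\mathcal A$ with $\|\dot A\|_{L^1W^{1,q}}\leq1$ on a bounded interval containing $0$, write $L=L_{A(t)}$, and study
\begin{equation}\label{eq:LinearWave}
\ddot w+Lw=g.
\end{equation}

Let $(w,\dot w)\in L^\infty\mathcal H^1$ be a solution. Differentiating $\|w\|_{L^2}^2+\langle L^{-1}\dot w,\dot w\rangle$ and using Gronwall's lemma, we find
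\begin{equation}\label{eq:LowEnergy}
\|(w,\dot w)\|_{L^\infty\mathcal H^0}\lesssim\|(w,\dot w)(0)\|_{\mathcal H^0}+\|g\|_{L^1H^{-1}}.
\end{equation}
For $g=0$ and coefficients which are smooth in time, solutions in $\mathcal H^1$ exist by \cite[Chapter~3]{LM}. Their energy $E=\|\dot w\|_{L^2}^2+\langle Lw,w\rangle$ obeys $|\dot E|\lesssim\|\dot A\|_{L^\infty}E$. Mollifying $A$ in time, we obtain weakly continuous solutions in our setting. They are unique by \eqref{eq:LowEnergy}. They are strongly continuous because the energy inequality holds in both time directions.

The propagator $U_A(t,t')$ is thus strongly continuous and uniformly bounded on $\mathcal H^1$ and $\mathcal H^0$. By interpolation the same holds on $\mathcal H^\sigma$. Estimate \eqref{eq:LowEnergy} also gives $\|U_A-U_{\tilde A}\|_{\mathcal H^1\to\mathcal H^0}\lesssim\|A-\tilde A\|_{L^\infty}$. By interpolation and density,
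\begin{equation}\label{eq:StrongConvergence}
A_k\to A\text{ in }L^\infty\quad\Longrightarrow\quad U_{A_k}\to U_A\text{ strongly on $\mathcal H^\sigma$, uniformly in }t,t'.
\end{equation}

\begin{lemma}\label{lem:Energy}
Let $(w_0,w_1)\in\mathcal H^{1+\sigma}$ and $g\in W^{1,1}_tH^{\sigma-1}$. Then \eqref{eq:LinearWave} has a unique solution with these initial data and $\partial_t^jw\in C_tH^{1+\sigma-j}$ for $j\leq2$. It satisfies
\[
\|w\|_X\lesssim\|(w_0,w_1)\|_{\mathcal H^{1+\sigma}}+\|g(0)\|_{H^{\sigma-1}}+\|\dot g\|_{L^1H^{\sigma-1}}.
\]
\end{lemma}

\begin{proof}
We look for $y=(y_1,y_2)\in C_t\mathcal H^\sigma$ with $y(0)=(w_1,g(0)-L(0)w_0)$ and
\begin{equation}\label{eq:Duhamel}
y(t)=U_A(t,0)y(0)+\int_0^tU_A(t,t')\big(0,(\dot g-\dot Lw)(t')\big)\,dt',\quad w=L^{-1}(g-y_2).
\end{equation}
By Lemma~\ref{lem:Elliptic} and \eqref{eq:Products}, the operator $\dot LL^{-1}$ has norm $O(\|\dot A\|_{W^{1,q}})$ on $H^{\sigma-1}$. So this Volterra equation has a unique solution, and $y$ and $w$ obey the asserted bound.

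Mild solutions in $\mathcal H^0$ of $\dot y_1=y_2$, $\dot y_2=-Ly_1+b$ with $b\in L^1H^{-1}$ satisfy
\[
\partial_t(L^{-1}y_2)=-y_1+L^{-1}b-L^{-1}\dot LL^{-1}y_2.
\]
This is clear in $\mathcal H^1$ and extends by density. With $b=\dot g-\dot Lw$ it yields $\dot w=y_1$. Hence $\ddot w=y_2=g-Lw$. Uniqueness follows from \eqref{eq:LowEnergy}.
\end{proof}

\subsection{Existence}

Let $(u_0,u_1)\in\mathcal D^s$ be close to $(u_0^*,u_1^*)$. By \eqref{eq:Compatibility},
\[
u_2=\Div DW(\nabla u_0)\in H^{1+\sigma},\qquad u_3=\Div(D^2W(\nabla u_0)\nabla u_1)\in H^\sigma.
\]
These functions depend continuously on the data. We choose $\mathcal U$ bounded and such that $\|u_0-u_0^*\|_{H^3}\leq\rho$ and $\|mu_0-u_2-f_*\|_{H^1}\leq\varepsilon/2$ on $\mathcal U$.

We shall fix $R$, then $R'$, and finally $T\leq1$. Let $\mathcal B$ be the set of functions $z$ on $[0,T]\times\Omega$ with
\[
(z,\dot z)(0)=(u_2,u_3),\qquad\|z\|_X\leq R,\qquad\|\nabla_{t,x}z\|_{L^2L^q}\leq R'.
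\]
By weak-$*$ compactness, $\mathcal B$ is complete for the metric
\[
d(z,\tilde z)=\|(z-\tilde z,\partial_t(z-\tilde z))\|_{L^\infty\mathcal H^0}.
\]
Given $z\in\mathcal B$, we define
\[
Z(t)=u_0+tu_1+\int_0^t(t-t')z(t')\,dt',\qquad f=mZ-z,\qquad u=\Psi(f).
\]
This is possible for small $T$, since interpolation gives $\|f(t)-f(0)\|_{H^1}\leq C(R)T^\sigma$. We put
\[
v=\dot u,\qquad A=D^2W(\nabla u),\qquad G=\dot A\nabla v=D^3W(\nabla u)[\nabla v,\nabla v].
\]

By \eqref{eq:PsiLipschitz}, $u$ is Lipschitz in time with values in $H^{2+\sigma}$. Taking difference quotients twice in \eqref{eq:NonlinearElliptic}, we obtain
\begin{equation}\label{eq:Differentiated}
Lv=\dot f,\qquad L\dot v=\ddot f+\Div G.
\end{equation}
We have $u(0)=u_0$ by uniqueness in Lemma~\ref{lem:Psi}, and then $v(0)=u_1$. Lemmas~\ref{lem:Elliptic} and~\ref{lem:Psi} yield
\[
\|u\|_{L^\infty H^s}+\|v\|_{L^\infty H^{s-1}}+\|\dot v\|_{L^\infty H^{s-2}}\leq C(R),\qquad\|v\|_{L^2W^{2,q}}\leq C(R,R').
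\]
We extend $A$, $G$, and $z$ to $I$ by their values at $t=0$ and $t=T$. On $[0,T]$ we have $\dot G=2\dot A\nabla\dot v+D^4W(\nabla u)[\nabla v,\nabla v,\nabla v]$. The embeddings and product rules above thus imply
\begin{align}
\|A\|_{W^{1,16}(I\times\Omega)}+\|G\|_{H^1(I\times\Omega)}&\leq C(R),\label{eq:BoundR}\\
\|\dot A\|_{L^1W^{1,q}}+\|\dot G\|_{L^1H^\sigma}&\leq C(R,R')T^{1/2}.\label{eq:BoundT}
\end{align}

Let $w=\Phi(z)$ be the solution on $I$ of
\begin{equation}\label{eq:Iteration}
\ddot w+Lw=mz+\Div G,\qquad(w,\dot w)(0)=(u_2,u_3).
\end{equation}
The right-hand side at $t=0$ depends only on the data. For small $T$, Lemma~\ref{lem:Energy} and \eqref{eq:BoundT} give
\[
\|w\|_X\leq C_1+C(R,R')T^{1/2}\leq C_1+1,
\]
where $C_1$ does not depend on $R$ and $R'$. We set $R=C_1+1$. By interpolation, $\|w\|_{H^{1+\sigma}(I\times\Omega)}\lesssim R$. Theorem~\ref{thm:Strichartz} with $F=m(z-w)$ and \eqref{eq:BoundR} bound $\|\nabla_{t,x}w\|_{L^2(0,1;L^q)}$ by a constant depending only on $R$. We take this constant as $R'$. Then $\Phi$ maps $\mathcal B$ into itself. The same bounds hold if $A$, $G$, and $z$ in \eqref{eq:Iteration} are replaced by their initial values. Hence $\mathcal B$ is not empty.

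Let $\tilde z\in\mathcal B$ be a second element and $d=d(z,\tilde z)$. We have $\|u-\tilde u\|_{L^\infty H^2}\lesssim d$ by \eqref{eq:PsiLipschitz}, and thus $\|A-\tilde A\|_{L^\infty L^6}\lesssim d$. The equation
\[
L(v-\tilde v)=\partial_t(f-\tilde f)+\Div((A-\tilde A)\nabla\tilde v)
\]
gives $\|v-\tilde v\|_{L^\infty H^1}\leq C(R)d$. The difference $w-\tilde w$ solves \eqref{eq:LinearWave} with
\[
g=m(z-\tilde z)+\Div\big(G-\tilde G+(A-\tilde A)\nabla\tilde w\big),
\]
and at each time
\[
\|g\|_{H^{-1}}\leq C(R)\big(1+\|\nabla v\|_{L^\infty}+\|\nabla\tilde v\|_{L^\infty}+\|\nabla\tilde w\|_{L^3}\big)d.
\]
By \eqref{eq:LowEnergy}, we get $d(w,\tilde w)\leq C(R,R')T^{1/2}d$. So $\Phi$ is a contraction for small $T$, uniformly on $\mathcal U$.

At the fixed point $z=w$, equations \eqref{eq:Differentiated} and \eqref{eq:Iteration} give
\[
L\dot v=mz-\ddot z+\Div G=Lz.
\]
Hence $\ddot u=z$ and $u=Z$. Now \eqref{eq:NonlinearElliptic} becomes $\ddot u=\Div DW(\nabla u)$, so $u$ solves \eqref{eq:Elasticity}. Lemma~\ref{lem:Energy} gives the continuity in \eqref{eq:Class} for $j=2,3$. For $j=0,1$ it follows from $u=\Psi(f)$ and $v=L^{-1}\dot f$. Finally, $\nabla v\in L^2W^{1,q}\subseteq L^2L^\infty$.

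\subsection{Uniqueness and continuous dependence}

Let $\tilde u$ be any solution in the class \eqref{eq:Class} with the same data, and let $e=\tilde u-u$. Following Dafermos \cite{Dafermos}, we use the relative energy
\[
E=\int_\Omega\tfrac12|\dot e|^2+\tfrac m2|e|^2+W(\nabla\tilde u)-W(\nabla u)-DW(\nabla u):\nabla e\,dx.
\]
The equations imply
\[
\dot E=\int_\Omega m\,e\cdot\dot e+\nabla v:\big(DW(\nabla\tilde u)-DW(\nabla u)-A\nabla e\big)\,dx.
\]
As long as $\|\nabla e\|_{L^\infty}$ is small, we have $E\sim\|\dot e\|_{L^2}^2+\|e\|_{H^1}^2$ and $\dot E\lesssim(1+\|\nabla v\|_{L^\infty})E$. Gronwall's lemma and continuity in time give $\tilde u=u$.

Next, consider a convergent sequence of data in $\mathcal U$. We mark the associated solutions by a superscript $k$ and the solution for the limit by none. The contraction estimate, with the difference of the data included, gives $d(w^k,w)\to0$. By interpolation with the uniform bounds,
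\[
A^k\to A\text{ in }L^\infty H^2,\qquad\nabla v^k\to\nabla v\text{ in }L^\infty H^{5/4},\qquad\dot A^k\to\dot A\text{ in }L^2W^{1,\tilde q}
\]
for $3<\tilde q<q$. In particular, $g^k=mw^k+\Div G^k$ tends to $g=mw+\Div G$ in $L^\infty H^{\sigma-1}$. The source in \eqref{eq:Duhamel} equals
\[
b=\dot g-\dot Lw=m\dot w+\Div\big(3\dot A\nabla w+D^4W(\nabla u)[\nabla v,\nabla v,\nabla v]\big).
\]
By \eqref{eq:Products},
\[
\|b^k-b\|_{L^1H^{\sigma-1}}\leq C(R,R')T^{1/2}\|w^k-w\|_X+o(1).
\]
From \eqref{eq:Duhamel} and \eqref{eq:StrongConvergence} we obtain the same bound, first for $\|y^k-y\|_{L^\infty\mathcal H^\sigma}$ and then for $\|w^k-w\|_X$. For small $T$ it follows that $\|w^k-w\|_X\to0$. Lemma~\ref{lem:Psi} now gives $u^k\to u$ in $C_tH^s$, and \eqref{eq:Differentiated} gives $v^k\to v$ in $C_tH^{s-1}$. This proves Theorem~\ref{thm:LWP}. \qed

\section{Absence of flat branches of surface waves}\label{sec:Surface}

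\subsection{The Stroh formalism}

We recall the first order formulation from \cite{Stroh,BL}. For an elliptic tensor $A$, let
\begin{gather*}
Q=A((\xi',0)),\qquad R=\xi_1A^{13}+\xi_2A^{23},\qquad\Gamma=(A^{33})^{-1},\\
B(\eta)=Q-R\Gamma R^t-\tau^2,\qquad N(\eta)=\begin{pmatrix}-\Gamma R^t&\Gamma\\-B&-R\Gamma\end{pmatrix}.
\end{gather*}
To a function $v$ on $\R_+$ we associate $\psi=-iA^{33}v'+R^tv$, so that $i\psi$ is the traction. Completing the square gives
\[
a_\eta(v,v)=\int_0^\infty(\Gamma\psi\cdot\bar\psi+Bv\cdot\bar v)\,dx_3.
\]
Likewise, for $b\in\R^3$,
\begin{equation}\label{eq:Bmin}
Bb\cdot b=\min\{AH:H\mid H=b\otimes(\xi',0)+c\otimes e_3,\ c\in\R^3\}-\tau^2|b|^2.
\end{equation}
The differential equation belonging to $a_\eta$ is $Y'=iNY$ for $Y=(v,\psi)$. Its solutions satisfy $(\bar v\cdot\psi)'=-i(\Gamma\psi\cdot\bar\psi+Bv\cdot\bar v)$. For decaying solutions we infer
\begin{equation}\label{eq:Flux}
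\overline{v(0)}\cdot\psi(0)=i\,a_\eta(v,v).
\end{equation}

The matrix $N$ is symmetric for the nondegenerate \emph{bilinear} form
\[
\langle(v,\psi),(\tilde v,\tilde\psi)\rangle=v\cdot\tilde\psi+\psi\cdot\tilde v
\]
on $\C^6$. Its generalized eigenspaces are therefore mutually orthogonal. The form vanishes on the space $\mathcal L=\C^3\times\{0\}$ of traction-free boundary values, which we identify with $\C^3$. For $a,b\in\mathcal L$ we have $\langle Na,b\rangle=-Ba\cdot b$.

For $a\in\mathcal L$, let $K(a)=\operatorname{span}\{N^ja:j\geq0\}$, and let $\operatorname{sp}(a)$ be the spectrum of $N$ on $K(a)$. This is the set of eigenvalues along which $a$ has a nonzero component. We call $\eta$ \emph{exceptional} if there are $a,b\in\mathcal L$ with
\begin{equation}\label{eq:Exceptional}
\dim K(a)=\dim K(b)\geq1,\qquad\operatorname{sp}(a)\cap\operatorname{sp}(b)=\emptyset.
\end{equation}
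This definition also makes sense for complex $\eta$. It allows us to continue a flat branch algebraically to frequencies where no surface wave exists.

\begin{lemma}\label{lem:Continuation}
A flat branch lies in a plane $\Pi$ through the origin, and the exceptional points are dense in $\Pi$.
\end{lemma}

\begin{proof}
Let the branch be given by $\ell$. The surface frequencies form a cone. For $\xi'$ in the interior of the disc and $r$ close to $1$, the square of $r\ell(\xi'/r)=\ell(\xi')+(r-1)\ell(0)$ is thus an eigenvalue of the self-adjoint operator defined by $a_{(0,\xi')}$. There are only countably many eigenvalues. Hence $\ell(0)=0$.

At a surface frequency there is $0\neq a\in\mathcal L$ such that $e^{ix_3N}a$ decays. This means that $\operatorname{sp}(a)$ lies in the open upper half-plane. Since $N$ is real, \eqref{eq:Exceptional} holds with $b=\bar a$.

Condition \eqref{eq:Exceptional} says that the minimal polynomials of $a$ and $b$ with respect to $N$ have the same positive degree and nonzero resultant. The matrix $N$ is polynomial in $\eta$. By Chevalley's theorem, the exceptional points form a constructible subset of the complexification of $\Pi$. This subset contains an open piece of $\Pi$, so it is Zariski dense. It therefore contains the complement of an algebraic curve.
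\end{proof}

\subsection{Exceptional points in the coercive region}

We call $\eta\in\R^3$ \emph{coercive} if $a_\eta(v,v)\geq c_0\|v\|_{H^1}^2$ for some $c_0>0$ and all $v$. This is an open condition on $(A,\eta)$. At a coercive point, $N$ has no real eigenvalue. Indeed, cutting off a solution $e^{ipx_3}v_0$ with real $p$ on a long interval would violate coercivity.

The next lemma uses that $v$ has exactly three components.

\begin{lemma}\label{lem:Algebra}
Let $\eta$ be coercive and exceptional. Then $B(\eta)\geq c_0\min|\operatorname{Im}p|$, where $p$ runs through the eigenvalues of $N$.
\end{lemma}

\begin{proof}
Let $P_\pm$ be the spectral projections of $N$ for the upper and lower half-plane, and let $J=-i(P_+-P_-)$. This is a real matrix and a polynomial in $N$. Hence $\Lambda(a,b)=\langle Ja,b\rangle$ is a real symmetric form on $\mathcal L$. It is one of the Barnett--Lothe tensors, and we recall why it is positive.

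For $a\in\mathcal L$, write $P_\pm a=(v_\pm,\pm\psi)$. Both $P_+a$ and $\overline{P_-a}$ generate decaying solutions. Let $E_+$ and $E_-$ be the values of $a_\eta$ on these. By \eqref{eq:Flux} and $|v(0)|\leq\|v\|_{H^1}$,
\begin{equation}\label{eq:Lambda}
\Lambda(a,\bar a)=-2i\,\psi\cdot(\bar v_++\bar v_-)=2(E_++E_-)\geq c_0|a|^2.
\end{equation}
If $\operatorname{sp}(a)$ and $\operatorname{sp}(\bar a)$ are disjoint, then $\langle Ja,\bar a\rangle=0$. We conclude that
\begin{equation}\label{eq:Pair}
\operatorname{sp}(a)\text{ contains a conjugate pair for every }0\neq a\in\mathcal L.
\end{equation}
Let $a,b$ satisfy \eqref{eq:Exceptional}, with common dimension $k$. The spaces $K(a)$ and $K(b)$ are orthogonal and intersect trivially. Together with \eqref{eq:Pair}, this gives $k\in\{2,3\}$.

Suppose that $k=3$, so that $\C^6=K(a)\oplus K(b)$. By \eqref{eq:Pair}, the eigenvalues on $K(a)$ are $p_1,\bar p_1,p$, and those on $K(b)$ are $p_2,\bar p_2,p'$, counted with multiplicity. Since $N$ is real and has no real eigenvalues, $p'=\bar p$. As the two spectra are disjoint, $p\notin\{p_1,\bar p_1,p_2,\bar p_2\}$. Hence $p$ is simple, and $\operatorname{sp}(a)\cap\operatorname{sp}(\bar b)=\{p\}$. The bilinear form is nondegenerate on the eigenline of $p$. It follows that $\langle a,\bar b\rangle\neq0$. This is impossible because $a,\bar b\in\mathcal L$.

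Thus $k=2$. By \eqref{eq:Pair}, $\operatorname{sp}(a)=\{p,\bar p\}$ with $\operatorname{Im}p>0$. The real matrix $(N-p)(N-\bar p)$ annihilates the real and the imaginary part of $a$. So we may take $a$ real, and likewise $b$. We have
\[
Na=pP_+a+\bar pP_-a=(\operatorname{Re}p)a-(\operatorname{Im}p)Ja.
\]
Therefore $K(a)=\operatorname{span}\{a,Ja\}$ and
\begin{equation}\label{eq:Eigenvector}
Ba\cdot e=(\operatorname{Im}p)\Lambda(a,e)\qquad\text{for all }e\in\mathcal L.
\end{equation}
The same holds for $b$ with its own eigenvalue, and $\Lambda(a,b)=0$.

Choose a real vector $0\neq c\in\mathcal L$ with $\Lambda(a,c)=\Lambda(b,c)=0$. Then $c$ lies in the orthogonal space of $K(a)\oplus K(b)$, which is two-dimensional and invariant under $N$. Hence $\dim K(c)=2$ by \eqref{eq:Pair}, and \eqref{eq:Eigenvector} applies to $c$ as well. Since $a,b,c$ is a $\Lambda$-orthogonal basis of $\R^3$, we obtain $B\geq\min|\operatorname{Im}p|\,\Lambda$. The claim follows from \eqref{eq:Lambda}.
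\end{proof}

\begin{proposition}\label{prop:Criterion}
Let $A$ be elliptic. Suppose that every plane through the origin which contains a non-coercive point $\eta\neq0$ also contains a coercive point where $B$ is not positive definite. Then $A$ is dispersive.
\end{proposition}

\begin{proof}
Assume that tensors $A_k\to A$ have flat branches in planes $\Pi_k$. We may suppose that $\Pi_k\to\Pi$. Each $\Pi_k$ contains a surface frequency of $A_k$ of length one, and this point is not coercive. So $\Pi$ contains a unit vector which is not coercive for $A$. By hypothesis, there is a coercive $\eta\in\Pi$ such that $B(\eta)$ is not positive definite.

Lemma~\ref{lem:Continuation} provides $\eta_k\to\eta$ such that $\eta_k$ is exceptional for $A_k$. For large $k$ these points are uniformly coercive, and the eigenvalues of the corresponding matrices $N$ stay away from $\R$. By Lemma~\ref{lem:Algebra}, the corresponding matrices $B$ are uniformly positive definite. They converge to $B(\eta)$, which is a contradiction.
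\end{proof}

\subsection{Proof of Theorem~\ref{thm:NoFlat}}

A rotation of $x$ preserves our hypotheses. So we may assume that the tangent half-space at $x\in\partial\Omega$ is $\R^3_+$. Let $F=\nabla u_0(x)$ and $A=D^2W(F)$. Testing Assumption~\ref{Assumption}(a) with functions concentrating at $x$, we find $\int A\nabla v:\nabla v\geq c\int|\nabla v|^2$ on $H^1(\R^3_+)$. Hence $A$ is elliptic, and $(0,\xi')$ is coercive for $\xi'\neq0$.

Let $S$ and $\mathsf C$ be the gradient and the Hessian of $\widetilde W$ at $\frac12F^tF$. Then $DW(F)=FS$ and
\[
AH:H=\mathsf C(\sym F^tH,\sym F^tH)+S:H^tH.
\]
The first condition in \eqref{eq:Compatibility} gives $Se_3=0$. With $\beta(\eta)=\sum_{j,k=1}^2S_{jk}\xi_j\xi_k-\tau^2$ we thus obtain
\[
a_\eta(v,v)=\int_0^\infty\mathsf C\big(\sym\nabla_{\xi'}(F^tv),\overline{\sym\nabla_{\xi'}(F^tv)}\big)+\beta(\eta)|v|^2\,dx_3.
\]
If $\eta\neq0$ and $\beta(\eta)\geq0$, then $\xi'\neq0$. In this case $\eta$ is coercive by Assumption~\ref{Assumption}(b) and Korn's inequality on the half-space.

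In \eqref{eq:Bmin} we choose $b$ and $c$ with $F^tb=e_3$ and $F^tc=-(\xi',0)$. Then $F^tH$ is skew-symmetric, and $Bb\cdot b\leq\beta(\eta)|b|^2$. Consequently, $B(\eta)$ is not positive definite if $\beta(\eta)\leq0$.

Let $\Pi$ be a plane through the origin which contains a non-coercive point $\eta_1\neq0$. Then $\beta(\eta_1)<0$. The plane also contains a point $\eta_0=(0,\xi')\neq0$, which is coercive. If $\beta(\eta_0)\leq0$, then $B(\eta_0)$ is not positive definite. If $\beta(\eta_0)>0$, then $\beta$ vanishes at some $\eta\neq0$ on the segment between $\eta_0$ and $\eta_1$. This point is coercive, and $B(\eta)$ is not positive definite. By Proposition~\ref{prop:Criterion}, $A$ is dispersive. Classical stiffness tensors are the case $F=1$, $S=0$. \qed

\end{document}
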